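# Entire minimizers of the planar Allen–Cahn system with potential |p(u)|²

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be a complex polynomial with simple zeros. We classify all entire minimizers $u:\mathbb R^2\to\mathbb C$ of $\int|\nabla u|^2+|p(u)|^2$. Up to an orthogonal change of variables, they are exactly the solutions of the complex gradient flow equation of a primitive $W$ of $p$. Apart from constants and one-dimensional walls, they correspond to convex polygons of critical values of $W$, and each $k$-gon carries a $(k-3)$-parameter family. The main new estimate is a sharp Modica inequality for planar systems, valid for every potential whose logarithm is subharmonic.

## 1. Introduction

We study entire solutions $u:\mathbb R^2\to\mathbb R^2$ of
$$\Delta u=\nabla V(u).\tag{1}$$
Put $e(u)=\frac12|\nabla u|^2+V(u)$ and $E(u,R)=\int_{B_R}e(u)$. A solution is a *minimizer* if no compactly supported Lipschitz perturbation lowers its energy.

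### Previous results

**Existence.** Bronsard, Gui and Schatzman [6] constructed a symmetric triple junction. Fusco [10] constructed $N$-junctions that minimize among equivariant maps. Alikakos and Geng [3], and Sandier and Sternberg [21], constructed minimizing triple junctions without symmetry.

Alikakos, Fusco and Geng [2] recently constructed minimizing four-junctions under a strict inequality on the surface tensions and angles. In the equality case they leave open both the existence of a four-phase minimizer and the existence of a family with two separated triple-junction cores. The same degeneracy occurs for the tensions given by any regular $N$-gon with $N\ge4$.

**Classification.** The only complete classification of minimizers that I know for a system with junctions is Geng's [12]. It concerns one quartic three-well potential, whose triple junction has a closed formula. Geng asks for a broader class of potentials with such rigidity.

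**Gradient estimate.** In the scalar case, Modica [19] proved $\frac12|\nabla u|^2\le V(u)$, which yields the monotonicity formula. For systems this can fail [22, 23]. Bethuel [5] describes as widely open the question of which conditions on the potential restore it. Substitutes in the sharp-interface limit appear in [5, 18].

**Supersymmetric junctions.** Gibbons and Townsend [13], and Carroll, Hellerman and Trodden [8], predicted junction solutions of equation (2) below. The existence argument in [8] for the flat target metric is heuristic. That paper also leaves open whether the moduli spaces of networks survive beyond the thin-wall limit. Exact solutions are known in other, specially chosen models [9].

### New results

**Theorem 1.** *Let $V\ge0$ be smooth on $\mathbb R^2$, with $V\Delta V\ge|\nabla V|^2$. Every bounded entire solution of (1) satisfies*
$$|\nabla u|^2+2|\det\nabla u|\le 2V(u),$$
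*and $E(u,R)/R$ is nondecreasing in $R$.*

The hypothesis says that $\log V$ is subharmonic. It holds for $\prod_j|u-a_j|^2$ with arbitrary points $a_j$.

Identify $\mathbb R^2$ with $\mathbb C$, and write $\partial=\partial_1-i\partial_2$ and $\bar\partial=\partial_1+i\partial_2$, so that $\partial\bar\partial=\Delta$. Except in Section 2 we take
$$V=\tfrac12|p|^2,\qquad \nabla V=p\,\overline{p'},\qquad W'=p,$$
where $p$ is a polynomial of degree at least two with simple zeros. Its zero set $Z$ is the set of *wells*. We use the following terms.

* A solution is *trivial* if it is identically equal to a well.
* A solution is *BPS* if, after an orthogonal change of the variable $x$, it satisfies
$$\partial u=\overline{p(u)}.\tag{2}$$
* A *wall* is a map $\gamma(x\cdot n)$, where $\gamma$ is a bounded nonconstant solution of $\gamma'=\zeta\overline{p(\gamma)}$ and $|n|=|\zeta|=1$. Such a $\gamma$ is a gradient line of $\operatorname{Re}(\bar\zeta W)$. It joins two wells $a,b$, and $W\circ\gamma$ traces the segment from $W(a)$ to $W(b)$. Its *tension* is $\int|p(\gamma)|^2=|W(b)-W(a)|$. Walls are BPS.
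* An *admissible polygon* $(P,f)$ is a compact convex polygon $P$ with corners $w_1,\dots,w_k$, $k\ge3$, together with a continuous map $f:P\to\mathbb C$ such that $W\circ f=\mathrm{id}$ and $f^{-1}(Z)=\{w_1,\dots,w_k\}$. There are finitely many.

For $c\in\mathbb R^k$ put $\ell_j(x)=w_j\cdot x+c_j$ and $L=\max_j\ell_j$. Let $\Gamma_c$ be the network of segments and rays on which $L$ is not differentiable.

**Theorem 2.**

(a) *An entire solution is a minimizer if and only if it is BPS.*

(b) *For every admissible $(P,f)$ and every $c\in\mathbb R^k$ there is exactly one $\phi\in C^2(\mathbb R^2)$ with*
$$\nabla\phi\in\operatorname{int}P,\qquad \Delta\phi=|p(f(\nabla\phi))|^2,\qquad \inf(\phi-\ell_j)=0\ \text{ for all }j.\tag{3}$$
*The **junction** $u=f(\nabla\phi)$ solves (2) and is a diffeomorphism onto $f(\operatorname{int}P)$. It converges to a wall along each ray of $\Gamma_c$, and*
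$$|u(x)-f(w_j)|\le Ce^{-\kappa\operatorname{dist}(x,\Gamma_c)}\quad\text{where }\ell_j(x)=L(x),\tag{4}$$
*with $C,\kappa>0$ independent of $c$.*

(c) *Every entire solution of (2) is trivial, a wall, or a junction. Two junctions differ by a rigid motion of the domain if and only if they have the same $(P,f)$ and $c_j-c_j'$ is an affine function of $w_j$.*

Thus, modulo rigid motions, the minimizers attached to an admissible $k$-gon are parametrized by $\mathbb R^{k-3}$. All of them give equality in Theorem 1.

The next result does not assume minimality. Let $\Theta(u)=\lim_{R\to\infty}E(u,R)/R$, and let $\sigma_*$ be the least tension of a wall.

**Theorem 3.** *If $0<\Theta(u)<\infty$, then $\Theta(u)$ is a finite sum of wall tensions. If $0<\Theta(u)<4\sigma_*$, then $u$ is a wall or, up to a rigid motion, a junction with $k=3$.*

**Corollary 4.** *Let $V=\frac12|1-u^N|^2$ with $N\ge3$. Up to rigid motions, the minimizers are:*

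* *the $N$ wells;*
* *one wall for each pair of wells;*
* *a family parametrized by $\mathbb R^{k-3}$ for each set of $k\ge3$ wells.*

*For $N=3$ the minimizing triple junction is unique and has dihedral symmetry. For $N=4$ the four-phase minimizers form one line. It consists of a symmetric cross and of solutions whose networks have two triple points at any prescribed distance.*

This answers the question in [12] and the existence and moduli questions in [8]. It also answers both questions in [2] for the potential $|1-u^4|^2$. I do not treat arbitrary potentials with the same tensions. Geng's potential is not of the form $|p|^2$, so his theorem is not a special case of ours.

### Method

The starting point is Haydys's construction of the Fukaya–Seidel category [16]. He replaces vanishing cycles by gradient lines of $\operatorname{Re}(e^{-i\theta}W)$, and holomorphic discs by perturbed holomorphic maps of the whole plane with necks asymptotic to such lines. He controls these maps by an energy identity and by applying the maximum principle to $W\circ u$. Equation (2) is his equation with constant $\theta$.

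Here the energy identity shows that such planes are Allen–Cahn minimizers, and passing to $W\circ u$ produces the scalar problem (3). For the converse we need a substitute for $W\circ u$ on arbitrary solutions of (1). Theorem 1 shows that the gradient of the Airy stress function is one.

Several other ideas are borrowed.

* The polygon in the $W$-plane and the real potential of $W\circ u$ appear in [8]. Polygons of critical values are central in [11, 17].
* Walls for the potentials $|p|^2$ were studied in [1].
* The Airy function, and its convexity under Modica's inequality, are in [22].
* The use of translation limits for gradient bounds follows [7].
* Our supersolution has the log-sum-exp form that underlies the exact junctions in [9, 12].

Throughout, $C$ and $\kappa$ denote positive constants. A bounded solution has bounded derivatives of all orders, so its translates are precompact in $C^\infty_{loc}$. We call their limits *translation limits*.

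## 2. Proof of Theorem 1

Put $\alpha=\partial u$, $\beta=\bar\partial u$ and $G=\nabla V(u)\in\mathbb C$, so that $\bar\partial\alpha=\partial\beta=G$. We have
$$|\alpha|^2=|\nabla u|^2+2\det\nabla u,\qquad|\beta|^2=|\nabla u|^2-2\det\nabla u.$$
We must show that $A=|\alpha|^2-2V(u)$ and $A'=|\beta|^2-2V(u)$ are nonpositive.

**An identity.** Let $m=\frac12(\Delta V)(u)$ and $K=(V\Delta V-|\nabla V|^2)(u)$. Both are nonnegative. The chain rule gives
$$\partial G=m\alpha+m_1\bar\beta,\qquad\bar\partial G=m\beta+m_1\bar\alpha,\qquad\partial(2V(u))=\bar G\alpha+G\bar\beta,$$
where $m_1=\frac12(V_{11}-V_{22})+iV_{12}$. Hence
$$\partial A=\bar\alpha\,\partial\alpha-G\bar\beta.$$
Apply $\bar\partial$. The terms containing $m_1$ cancel, leaving
$$\Delta A=|\partial\alpha|^2-|G|^2+m(A-A').$$
Multiply by $|\alpha|^2$ and substitute $\bar\alpha\,\partial\alpha=\partial A+G\bar\beta$. Since $m|\alpha|^2-|G|^2=mA+K$, we obtain
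$$|\alpha|^2\Delta A=|\partial A|^2+2\operatorname{Re}(\bar G\beta\,\partial A)+(A-A')(mA+K).\tag{5}$$

**The maximum principle.** Suppose $M=\sup\max(A,A')>0$. A reflection of the domain exchanges $A$ and $A'$. After passing to a translation limit, we may therefore assume $A,A'\le M$ and $A(0)=M$.

Near any point where $A=M$ we have $\alpha\ne0$, $mA+K\ge0$ and $A-A'\ge A-M$. So (5) gives
$$\Delta(A-M)\ge b\cdot\nabla(A-M)+b_0(A-M)$$
with locally bounded $b$ and $b_0\ge0$. By the strong maximum principle, $\{A=M\}$ is open. Therefore $A\equiv M$.

**Excluding $A\equiv M$.** Give the target the metric $\mathfrak g=\Lambda|dv|^2$, where $\Lambda=M+2V$. It is complete. It has nonpositive curvature, because
$$\tfrac12\Delta\log\Lambda=\frac{M\Delta V+2(V\Delta V-|\nabla V|^2)}{\Lambda^2}\ge0.$$
Choose a point $o$ outside the closure of the range of $u$, and let $\chi=\operatorname{dist}_{\mathfrak g}(o,\cdot)^2$. By the Cartan–Hadamard and Hessian comparison theorems, $\chi$ is smooth, $\operatorname{Hess}_{\mathfrak g}\chi>0$, and $\nabla\chi\ne0$ away from $o$.

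After another translation limit, $\chi\circ u$ has a maximum at $0$, and still $A\equiv M$. At $0$ the image of $\nabla u$ is orthogonal to $\nabla\chi$. Thus $\det\nabla u=0$ and $|\nabla u|^2=|\alpha|^2=\Lambda$ there. If $\tau$ is a Euclidean unit vector orthogonal to $\nabla\chi$, then at $0$
$$\Delta(\chi\circ u)=\Lambda\,\nabla^2\chi(\tau,\tau)+\nabla\chi\cdot\nabla V=\Lambda\operatorname{Hess}_{\mathfrak g}\chi(\tau,\tau)>0.$$
This is impossible at a maximum, so the inequality is proved.

**Monotonicity.** Write $E(R)=E(u,R)$ and $F(R)=\int_{B_R}2V(u)$. The inequality gives $E\le F\le2E$. Pohozaev's identity reads $F/R=E'-\int_{\partial B_R}|u_r|^2$. Hence
$$\Big(\frac ER\Big)'=\frac{F-E}{R^2}+\frac1R\int_{\partial B_R}|u_r|^2\ge0.\tag{6}$$
∎

## 3. The polygon of a solution

From now on $V=\frac12|p|^2$, so that $K=0$.

Every entire solution is bounded, by the Keller–Osserman argument. Indeed, $z=|u|^2$ satisfies $\Delta z\ge2u\cdot\nabla V(u)\ge\kappa z^2$ wherever $z$ exceeds some constant $z_0$. Compare $z$ on $B_R(x_0)$ with $z_0+24\kappa^{-1}R^2(R^2-|x-x_0|^2)^{-2}$ and let $R\to\infty$. This gives $z\le z_0$.

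Let $\lambda_1\ge\lambda_2\ge0$ be the singular values of $\nabla u$. Theorem 1 says that
$$\lambda_1+\lambda_2\le|p(u)|.\tag{7}$$

**Lemma 5.** *A nontrivial solution omits $Z$. If equality holds in (7) at one point, the solution is BPS. If also $\lambda_2=0$ at that point, it is a wall.*

*Proof.* For $a\in Z$, (7) gives $|\nabla u|\le C|u-a|$. By Gronwall's inequality along lines, $u$ either omits $a$ or equals it identically.

Suppose equality holds at a point. After a reflection, $A=0$ there. Near any zero of $A$ we have $\alpha\neq0$, and (5) has the form $\Delta A=b\cdot\nabla A+b_0A$ with locally bounded coefficients. Since $A\le0$, the strong maximum principle gives $A\equiv0$.

Thus $\zeta=\alpha/\overline{p(u)}$ has modulus one. Moreover
$$\bar\partial\zeta=\frac{\overline{p'(u)}}{\overline{p(u)}^{\,2}}\big(|p(u)|^2-|\alpha|^2\big)=0,$$
so $\zeta$ is constant. Replacing $u(x)$ by $u(\omega x)$ with $|\omega|=1$ multiplies $\alpha$ by $\omega$ and $\beta$ by $\bar\omega$. Hence $u$ is BPS.

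If also $\lambda_2=0$ at the point, then both $A$ and $A'$ vanish there. So $\alpha$ and $\beta$ are both constant unimodular multiples of $\overline{p(u)}$. After a rotation they are equal. Then $\partial_2u=0$, and $u$ is a wall. ∎

### The Airy function

By (1), the rows of the following symmetric matrix are curl-free. It is therefore the Hessian of a function $\phi$, unique up to affine functions:
$$\nabla^2\phi=(\nabla u)^T\nabla u+\big(V(u)-\tfrac12|\nabla u|^2\big)I.$$
Equivalently, $\partial(\nabla\phi)=\Delta\phi=|p(u)|^2$ and $\bar\partial(\nabla\phi)=\bar\alpha\beta$. In particular, up to additive constants,
$$\nabla\phi=W(u)\ \text{ for a solution of (2)},\qquad\nabla\phi=n\bar\zeta\,W(u)\ \text{ for a wall}.\tag{8}$$

The matrices $\nabla^2\phi$ and $(\nabla u)^T\nabla u$ have the same eigenvectors. The eigenvalues $\mu_1\ge\mu_2$ of $\nabla^2\phi$ satisfy
$$2(\mu_1-|p|\lambda_1)=(|p|-\lambda_1)^2-\lambda_2^2,\qquad2(\mu_2-|p|\lambda_2)=(|p|-\lambda_2)^2-\lambda_1^2.$$
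By (7), $\phi$ is convex and
$$|p(u)|\,|\nabla u\,\xi|\le|\nabla^2\phi\,\xi|\qquad(\xi\in\mathbb R^2).\tag{9}$$
For a nontrivial solution, Lemma 5 gives two further facts:

* If $u$ is not BPS, then (9) is strict everywhere for $\xi\ne0$.
* If $\mu_2=0$ at one point, then $\lambda_2=0$ and $\lambda_1=|p|$ there, so $u$ is a wall.

For the rest of this section, $u$ is neither trivial nor a wall. Then $\nabla^2\phi>0$, so $\nabla\phi$ is a diffeomorphism onto an open convex set $\Omega$ [20, Theorem 26.5]. Put $P=\overline\Omega$ and $h(\nu)=\sup_{q\in P}q\cdot\nu$. Convexity gives
$$\nabla\phi(R\nu)\cdot\nu\ \uparrow\ h(\nu)\qquad(R\to\infty).\tag{10}$$
Consequently
$$\frac{F(R)}R=\int_{S^1}\nabla\phi(R\nu)\cdot\nu\,d\nu\ \longrightarrow\ \int_{S^1}h.$$
Since $E\le F\le 2E$, it follows that $\Theta<\infty$ exactly when $P$ is bounded. In that case (6) forces $\liminf(F-E)/R=0$, and Cauchy's perimeter formula gives
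$$\Theta=\text{perimeter of }P.\tag{11}$$

Let $d$ be the length metric $|p(v)|\,|dv|$ on $\mathbb C$. It induces the usual topology, and $d(a,b)\ge|W(a)-W(b)|$. By (9), the map $f=u\circ(\nabla\phi)^{-1}$ extends continuously to $P$, and
$$d(f(q),f(q'))\le|q-q'|.\tag{12}$$
If $u$ is not BPS, then (12) is strict whenever $q\neq q'$ and the segment $[q,q']$ meets $\Omega$.

**Proposition 6.** *Suppose $\Theta<\infty$. Then $f^{-1}(Z)$ is a finite set $\{q_1,\dots,q_k\}\subset\partial P$ with $k\ge3$. In counterclockwise order, the segments $[q_j,q_{j+1}]$ make up $\partial P$. The length of each is a wall tension, and $W\circ f$ is a Euclidean isometry on each.*

Some of the $q_j$ may lie inside sides of $P$.

*Proof.* By Lemma 5, $f^{-1}(Z)\subset\partial P$.

*Step 1: boundary points not mapped to wells.* Let $q\in\partial P$ with $f(q)\notin Z$, and choose $x_i$ with $\nabla\phi(x_i)\to q$. Translation by $x_i$ gives a limit solution $u_\infty$ with an Airy function $\phi_\infty$ such that
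$$\nabla\phi_\infty\in P,\qquad\nabla\phi_\infty(0)=q,\qquad u_\infty=f(\nabla\phi_\infty).$$
The solution $u_\infty$ is nontrivial. By the inverse function theorem, $\nabla^2\phi_\infty(0)$ is singular. So $u_\infty$ is a wall.

By (8), the range of $\nabla\phi_\infty$ is an open segment $I\subset P$ whose length is the tension, and $W\circ f$ is an isometry on $I$. The segment contains $q$, so it lies in $\partial P$. The map $f$ sends its endpoints, and none of its other points, to $Z$.

Thus every component of $\partial P\setminus f^{-1}(Z)$ is such a segment. Each has length at least $\sigma_*$, so there are finitely many. It remains to show that no arc of $\partial P$ is mapped to a well $a$.

*Step 2: there is little energy near a well.* Choose $\delta_0$ so small that $|v-a|\le C|p(v)|$ and $(v-a)\cdot\nabla V(v)\ge\kappa|p(v)|^2$ for $|v-a|\le2\delta_0$. Let $\eta\ge0$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\delta<\delta_0$ define
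$$Y(v)=\eta(s/\delta_0)\min(s,\delta)\frac{v-a}s,\qquad s=|v-a|.$$
Then $|Y|\le C|p|$, and $\nabla Y\ge-C\delta I$ as a quadratic form. Testing (1) with $\eta(|x|/R)Y(u)$ gives
$$\int_{B_R\cap\{|u-a|<\delta\}}|p(u)|^2\le C\Big(\delta+\frac1R\Big)E(2R)\le C(\delta R+1),$$
with $C$ independent of $\delta$. Hence there are arbitrarily large $r$ with
$$\int_{\partial B_r\cap\{|u-a|<\delta\}}|p(u)|^2\le C\delta.\tag{13}$$

*Step 3: no arc is mapped to a well.* Suppose $f=a$ on $\partial P\cap B_{4\varepsilon}(q)$, where $q\in\partial P$ and $\varepsilon$ is small. The domains $\nabla\phi(B_r)$ exhaust $\Omega$, so the curves $\nabla\phi(\partial B_r)$ converge to $\partial P$ in Hausdorff distance.

For large $r$, this curve meets $B_\varepsilon(q)$ and leaves $B_{2\varepsilon}(q)$. On its part inside $B_{2\varepsilon}(q)$ we have $|f-a|<\delta$. Since $0\le\nabla^2\phi\le|p(u)|^2I$, (13) bounds the length of that part by $C\delta$. So $\varepsilon\le C\delta$ for every small $\delta$, a contradiction. ∎

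**Lemma 7.** *If $k=3$ in Proposition 6, then $u$ is BPS.*

*Proof.* Here $P$ is a triangle, and $W\circ f$ is an isometry on each side. A triangle is determined by its side lengths, so $W\circ f$ agrees on $\partial P$ with a single Euclidean isometry. Thus $d(f(q),f(q'))\ge|q-q'|$ for all $q,q'\in\partial P$. So (12) is not strict on chords through $\Omega$. ∎

## 4. Proof of Theorem 2(a)

For any Lipschitz map $v$ we have the energy identity
$$e(v)=\tfrac12\big|\partial v-\overline{p(v)}\big|^2-\det\nabla v+\operatorname{div}W(v).$$
The integrals of the last two terms depend only on boundary values. Hence solutions of (2) are minimizers, and in particular they solve (1).

Conversely, suppose that $u$ is a minimizer and is not BPS. Comparison with a map equal to a well on $B_{R-1}$ gives $E(u,R)\le CR$. So Proposition 6 applies, and $k\ge4$ by Lemma 7.

Some chord between two of the $q_j$ meets $\Omega$. If $P$ has at least four corners, take a diagonal. Otherwise, join a point $q_j$ inside a side to the opposite corner. Relabel so that the chord is $[q_1,q_l]$, and put
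$$a_j=f(q_j),\qquad\sigma_j=|q_{j+1}-q_j|,\qquad\nu_j=-i(q_{j+1}-q_j)/\sigma_j.$$
The $\nu_j$ are the outer normals. By (11) and (12),
$$\Theta=\sum_j\sigma_j,\qquad d(a_j,a_{j+1})\le\sigma_j,\qquad d(a_1,a_l)<|q_l-q_1|.$$

**The blow-down.** On the open sector from $\nu_{j-1}$ to $\nu_j$, (10) gives $\nabla\phi(Rx)\to q_j$. So $u(Rx)\to u_0(x):=a_j$ there. The sector is empty if $q_j$ is not a corner.

**A cheaper partition.** We split the vertex of $u_0$, as is usual for minimal networks (compare [2]). Let $n=-i(q_l-q_1)/|q_l-q_1|$, so that
$$\sum_{j<l}\sigma_j\nu_j=|q_l-q_1|\,n.$$
The vectors $\nu_k,n,\nu_l$ are consecutive outer normals of the convex polygon $q_1q_lq_{l+1}\dots q_k$. So the counterclockwise angles from $\nu_k$ to $n$ and from $n$ to $\nu_l$ lie in $(0,\pi)$. The sector of the unit disc from $\nu_k$ to $\nu_l$ is therefore star-shaped about $tn$ for $0<t<1$. The points $\nu_1,\dots,\nu_{l-1}$ lie in order on its closed arc.

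For $j<l$, replace the interface $[0,\nu_j]$ by $[tn,\nu_j]$. Insert $[0,tn]$ as an interface between $a_1$ and $a_l$. This defines a piecewise constant map $v$ equal to $u_0$ outside $B_1$.

Weight each interface by the $d$-distance between the adjacent values. If some interfaces coincide, the triangle inequality only lowers their total weight. The weighted length in $B_1$ is at most
$$\sum_{j<l}\sigma_j|\nu_j-tn|+\sum_{j\ge l}\sigma_j+t\,d(a_1,a_l)=\Theta-t\big(|q_l-q_1|-d(a_1,a_l)\big)+O(t^2).$$
Fix $t$ and $\varepsilon>0$ so that this is at most $\Theta-2\varepsilon$.

**A cheaper map.** We use the standard recovery construction [4]. Two wells $a,b$ can be joined on a compact interval by a path with one-dimensional energy arbitrarily close to $d(a,b)$. To get one, traverse an almost shortest path with speed $(|p|^2+\delta^2)^{1/2}$ for small $\delta$.

Insert such paths across the edges of the network of $v(\cdot/R)$, and fill discs of fixed radius around its vertices by Lipschitz extension. This gives uniformly bounded Lipschitz maps $v_R$, equal to $v(\cdot/R)$ outside a neighbourhood of the network of fixed width. For large $R$,
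$$E(v_R,r)\le\Theta r-\varepsilon R\qquad(R\le r\le2R).$$

By dominated convergence, the integral of $e(u)+e(v_R)+|u-v_R|^2$ over $B_{2R}\setminus B_R$ is $o(R^2)$. It is therefore $o(R)$ over some annulus $B_{r+1}\setminus B_r$ with $R\le r\le2R-1$. Interpolate linearly from $v_R$ to $u$ across this annulus. The energy density of the interpolation is at most a constant times that integrand. Minimality gives
$$E(u,r)\le\Theta r-\varepsilon R+o(R).$$
This contradicts $E(u,r)/r\to\Theta$. ∎

## 5. Proof of Theorems 2(b), 2(c) and 3

### 5.1 Every solution of (2) has the stated form

Let $u$ solve (2) and be neither trivial nor a wall. By (8) we may take $\nabla\phi=W(u)$, which is bounded. Proposition 6 gives a polygon $P$ and a continuous map $f$ with $W\circ f=\mathrm{id}$. It sends the corners $w_j$, listed counterclockwise, to wells $a_j$.

Put $\rho=|p\circ f|^2$, so that $\Delta\phi=\rho(\nabla\phi)$. Inside $P$, the map $f$ is holomorphic with $f'=1/p(f)$. Hence $|\nabla\rho|=2|p'(f)|$, and $\rho$ is Lipschitz on $P$.

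**Corners.** We claim that $c_j:=\inf(\phi-w_j\cdot x)$ is finite. Choose a unit vector $n$ in the interior of the normal cone at $w_j$. By (10) and Dini's theorem, $\nabla\phi\to w_j$ uniformly at infinity in a narrow sector around $n$. Hence $u\to a_j$ there.

So for some $\varepsilon>0$ and all large $t$, the bounded function $z=|u-a_j|^2$ satisfies $\Delta z\ge\kappa z$ on $B_{\varepsilon t}(tn)$. Comparison with a radial solution shows that $z(tn)$ decays exponentially in $t$. The same is then true of $|\nabla\phi(tn)-w_j|$. The tangent planes of $\phi$ at $tn$ therefore converge to an affine function of slope $w_j$. It lies below $\phi$, which proves the claim.

**Sides.** Write $w_{j+1}-w_j=\sigma\tau$ with $\sigma>0$ and $|\tau|=1$, and let $\nu$ be the outer normal of this side. The function $(\phi-\ell_j)(s\tau+t\nu)$ is nonnegative and decreasing in $t$. As $t\to\infty$ it tends to a function $g(s)$, and the corresponding translates converge in $C^2_{loc}$. Thus
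$$g''=\rho(w_j+g'\tau),\qquad0\le g'\le\sigma,\qquad\inf g=0,\qquad\inf(g-\sigma s)=c_{j+1}-c_j.\tag{14}$$

Since $g$ is convex and both infima are finite, $g'$ runs from $0$ to $\sigma$. Since $\rho$ is Lipschitz, uniqueness for ordinary differential equations prevents $w_j+g'\tau$ from passing through a zero of $\rho$. So $f$ omits $Z$ on the open side. Therefore $(P,f)$ is admissible and $\phi$ solves (3).

We record two more consequences.

* The translates $u(\cdot+t\nu)$ converge to the wall $f(w_j+g'(x\cdot\tau)\tau)$.
* Conditions (14) determine $g$ from $c$. The differential equation determines $g'$ up to a translation, and the two infima fix the translation and the additive constant.

### 5.2 Uniqueness

Let $(P,f)$ be admissible and let $\phi$ solve (3). Then $\phi$ is smooth, and $u=f(\nabla\phi)$ satisfies $p(u)\,\partial u=\Delta\phi=|p(u)|^2$. So $u$ solves (2), and $\phi$ is an Airy function for it.

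As $\phi-\ell_j$ is bounded below, each $w_j$ lies in the closure of the range of $\nabla\phi$. Hence $u$ is neither trivial nor a wall, and $\nabla\phi$ is a diffeomorphism onto $\operatorname{int}P$. It follows that $u$ is an orientation-preserving diffeomorphism onto $f(\operatorname{int}P)$, and that §5.1 applies to it.

Let $\psi(q)=\sup_x(q\cdot x-\phi(x))$. Since $\psi(w_j)=-c_j$, the function $\psi$ is finite on $P$. A finite lower semicontinuous convex function on a polygon is continuous [20, Theorem 10.2]. On a side,
$$\psi(w_j+\theta\tau)=-c_j+\sup_s\big(\theta s-g(s)\big).$$
So $c$ determines $\psi$ on $\partial P$. In the interior,
$$\nabla^2\psi>0,\qquad\operatorname{tr}\big((\nabla^2\psi)^{-1}\big)=\rho>0.$$

Suppose that $\psi$ and $\tilde\psi$ come from two solutions of (3), and that $\max(\psi-\tilde\psi)>0$. For small $\varepsilon>0$, the function $(1+\varepsilon)\psi-\tilde\psi$ has an interior maximum. There $(1+\varepsilon)\nabla^2\psi\le\nabla^2\tilde\psi$. Inverting and taking traces gives $\rho/(1+\varepsilon)\ge\rho$, which is false. By symmetry $\psi=\tilde\psi$, so the two solutions coincide.

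### 5.3 Existence

Fix an admissible $(P,f)$. As above, $\rho=|p\circ f|^2$ is Lipschitz on $P$. It vanishes only at the corners. Because the zeros of $p$ are simple, the quantities $\rho(q)$, $|f(q)-f(w_j)|^2$ and $|q-w_j|$ are comparable near $w_j$. Thus on $P$
$$\rho(q)\ge\kappa\min_j|q-w_j|,\qquad|f(q)-f(w_j)|^2\le C|q-w_j|.\tag{15}$$

Extend $\rho$ to a bounded Lipschitz function on $\mathbb R^2$, and consider
$$\Delta\phi=\rho(\nabla\phi).\tag{16}$$
The comparison principle holds on bounded domains, because a subsolution minus a supersolution satisfies $\Delta z\ge-C|\nabla z|$. Each $\ell_j$ solves (16).

**A supersolution.** For $T>0$ put
$$U=T\log\sum_ie^{\ell_i/T},\qquad\pi_i=e^{(\ell_i-U)/T},\qquad q=\nabla U=\sum_i\pi_iw_i.$$
For every $j$,
$$T\Delta U=\sum_i\pi_i|w_i-q|^2\le\sum_i\pi_i|w_i-w_j|^2\le C(1-\pi_j).$$
Since $w_j$ is a corner, some unit vector $n$ satisfies $n\cdot(w_i-w_j)\ge\kappa$ for all $i\ne j$. Hence $|q-w_j|\ge\kappa(1-\pi_j)$. By (15), $\Delta U\le\rho(\nabla U)$ once $T$ is large. Fix such a $T$. It does not depend on $c$.

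**A solution.** Solve (16) on $B_R$ with boundary values $L$. Since $\rho$ is bounded and Lipschitz, a solution $\phi_R$ exists by Schauder's fixed point theorem, applied after subtracting the harmonic extension of the boundary values. Comparison gives $L\le\phi_R\le U$. By interior estimates, a subsequence converges in $C^2_{loc}$ to an entire solution with
$$L\le\phi\le U.\tag{17}$$
Since $\inf(U-\ell_j)=0$, we get $\inf(\phi-\ell_j)=0$.

**The gradient constraint.** Any entire solution of (16) that lies above $L$ lies above every $\phi_R$, and hence above $\phi$. Let $h(y)=\max_jw_j\cdot y$. The solution $\phi(\cdot-y)+h(y)$ lies above $L$, so
$$\phi(x)-\phi(x-y)\le h(y).$$
Therefore $z=h(y)-y\cdot\nabla\phi\ge0$ for each $y\ne0$.

This function belongs to $W^{2,s}_{loc}$ for all finite $s$ and satisfies $|\Delta z|\le C|\nabla z|$. By the strong maximum principle [14, Theorem 9.6], either $z>0$ or $z\equiv0$. The second case would give
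$$\phi(0)-t\,h(y)=\phi(-ty)\ge t\,h(-y)-C\qquad(t>0),$$
which is impossible because $h(y)+h(-y)>0$. Hence $\nabla\phi\in\operatorname{int}P$, and $\phi$ solves (3).

**The estimate (4).** Suppose $\ell_j(x)=L(x)$. Then $(\ell_j-\ell_i)(x)\ge|w_j-w_i|\operatorname{dist}(x,\Gamma_c)$ for all $i$. By (17),
$$0\le(\phi-\ell_j)(x)\le Ce^{-\kappa\operatorname{dist}(x,\Gamma_c)}.$$
The function $\phi-\ell_j$ is nonnegative on the plane, and its Hessian is at most $(\max_P\rho)I$. So $|\nabla\phi-w_j|^2\le2(\max_P\rho)(\phi-\ell_j)$. Now (15) gives (4). This completes the proof of Theorem 2(b).

### 5.4 Rigid motions, and Theorem 3

A junction $u$ determines $P=\overline{W(u(\mathbb R^2))}$ and $f$. It determines $\phi$, and hence $c$, up to a common additive constant. Translation by $y$ replaces $c_j$ by $c_j+w_j\cdot y$.

Suppose that $u$ and $u\circ O$ are both junctions, with $O$ orthogonal. Both preserve orientation, so $O$ is a rotation. Equation (2) then forces $O=I$. Together with §5.1, this proves Theorem 2(c). ∎

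For Theorem 3, a wall has $\Theta$ equal to twice its tension. For any other solution with $0<\Theta<\infty$, (11) and Proposition 6 express $\Theta$ as a sum of $k\ge3$ tensions. If $\Theta<4\sigma_*$, then $k=3$. Lemma 7 and Theorem 2(c) finish the proof. ∎

## 6. Proof of Corollary 4

Take $p=1-u^N$ and $W=u-u^{N+1}/(N+1)$, and put $r_N=N/(N+1)$. Since $\operatorname{Re}W'>0$ in the open unit disc, $W$ is injective on the closed disc. We have $W(0)=0$, and $|W|\ge r_N$ on the unit circle. So the inverse $f$ is defined and continuous on $\overline B_{r_N}$, and $f^{-1}(Z)=r_NZ$.

Hence every set of at least three wells spans an admissible polygon. Every pair of wells $a,b$ is joined by a wall of tension $r_N|a-b|$, obtained by lifting the chord.

For $|u|>1$ we have $u\cdot\nabla V=N(|u|^{2N}-\operatorname{Re}u^N)>0$. Applying this at a maximum of $|u|^2$ for a translation limit shows that every solution satisfies $|u|\le1$. Every admissible polygon is realized by a junction, so no other branch of $W^{-1}$ gives an admissible polygon or a wall. Theorem 2 now yields the list.

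The map $W$ commutes with the dihedral group of the wells. By uniqueness, the junction of the full $N$-gon with $c=0$ is equivariant. For $N=3$ it is the only junction up to rigid motions.

For $N=4$ the two tensions are $4\sqrt2/5$ and $8/5$. Their ratio is $\sqrt2$, which is the equality case of [2] for the right-angled cross. With $w_j=\frac45i^{\,j-1}$, each class of four-phase minimizers has exactly one representative $c=(t,0,t,0)$, $t\in\mathbb R$. For it,
$$L=\max\big(\tfrac45|x_1|+t,\ \tfrac45|x_2|\big).$$
For $t=0$ the network $\Gamma_c$ is a cross. For $t\ne0$ it has two triple points at distance $5|t|/2$. Estimate (4) localizes the solution around this network uniformly in $t$. ∎
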